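# The Langlands–Rapoport conjecture for general Shimura varieties

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the Langlands–Rapoport Conjecture, at all but finitely many primes, for every Shimura datum with cuspidal centre. Types $E_6$, $E_7$ and mixed type $D$ are included. It follows that Frobenius–Hecke traces on the compactly supported cohomology of these varieties are given by elliptic parts of stable trace formulas, as Kottwitz predicted.

# Introduction

## 0.1. The main results

Langlands proposed to compute the zeta function of a Shimura variety by comparing its points over finite fields with the trace formula. Langlands and Rapoport [LR] gave a conjectural description of these points, and Kottwitz [Ko90] stated the resulting identity of traces.

The existing proofs rest on isogenies of abelian varieties. Kottwitz proved his identity in PEL types A and C [Ko92], and Reimann proved the Langlands–Rapoport Conjecture for certain quaternionic varieties [Re]. In abelian type, Kisin [Ki] obtained the description of points up to an unspecified twist $\tau$. Kisin, Shin and Zhu [KSZ] controlled $\tau$ well enough to prove Kottwitz's identity. These methods do not reach the exceptional Shimura varieties, which have no known moduli interpretation.

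Let $(G,X)$ be a Shimura datum with reflex field $E$. We assume throughout, as Kottwitz did, that $Z_G^0$ is *cuspidal*: its $\mathbb Q$-split and $\mathbb R$-split ranks agree. Fix a reductive model of $G$ over some $\mathbb Z[1/N]$, and put $K_p=G(\mathbb Z_p)$.

**Theorem 1.** *For all but finitely many $p$, and every prime $\mathfrak p\mid p$ of $E$, the integral canonical model $\mathscr S$ of $\mathrm{Sh}_{K_p}(G,X)$ admits a bijection*
$$\mathscr S(\overline{\mathbb F}_p)\ \cong\ \coprod_\phi I_\phi(\mathbb Q)\backslash X_p(\phi)\times X^p(\phi),$$
*equivariant for Frobenius and $G(\mathbb A_f^p)$. Here $\phi$ runs over conjugacy classes of admissible morphisms.*

This is the original conjecture, with no twist. The implication from it to the trace formula is proved for arbitrary Shimura data in [KSZ]. In the notation of that work we obtain the following.

**Theorem 2.** *For $p$ as in Theorem 1, $f=1_{K_p}f^p$, and all sufficiently large $m$, Kottwitz's point counting formula holds, and*
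$$\sum_i(-1)^i\operatorname{tr}\big(f\times\Phi_{\mathfrak p}^m\mid \mathbf H^i_c(\mathrm{Sh},\xi)\big)=\sum_{\mathfrak e}\iota(\mathfrak e)\,ST^{H_1}_{\mathrm{ell},\chi_{H_1}}(f^{H_1}).$$

The finite set of excluded primes is not explicit. It comes from the integral models of Bakker–Shankar–Tsimerman [BST] and Madapusi–Youcis [MY], and from the compatibility theorems of [KP] and [HKKP]. We also use the Hodge conjecture for CM abelian varieties, proved in the recent preprint [OAI]. These inputs are stated in §1.2.

That [OAI] should remove $\tau$ in abelian type is anticipated in the postscript of [KSZ] and in [Mi26], which records the resulting PEL cases. Work of Lee and Madapusi on uniformization, CM lifts and point counting formulas for general integral canonical models is announced in [MY]. We have not seen it and do not use it.

## 0.2. Uniformization

The first task is to construct isogeny classes without abelian varieties. Fix an isocrystal $b$. The maps from open subsets of the local Shimura variety to the global one form a sheaf $\mathcal N$ on the $p$-adic period domain. Rapoport–Zink uniformization amounts to the assertion that $\mathcal N$ is constant.

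We first show that $\mathcal N$ is a local system. The reason is that the analogues of Oort's isogeny leaves lie in fixed loci of prime-to-$p$ Hecke operators, and so are algebraic. The Hecke operators come from Tate's finiteness argument, as adapted in [Ki] and [BST].

We then kill the monodromy with rational curves, as in the Campana–Kollár proof that rationally connected varieties are simply connected. The curves are supplied by the following result. It refines the connectedness theorem of Gleason and Lourenço [GL] for unramified groups and minuscule cocharacters.

**Theorem 3** (see Theorem 2.4). *For an unramified Hodge–Newton irreducible local Shimura datum, the non-admissible locus in the flag variety has codimension at least two.*

## 0.3. Comparison with admissible morphisms

An isogeny class together with a maximal torus in its automorphism group and a suitable cocharacter amounts to a special point. The same is true of admissible morphisms.

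A special point therefore gives two $\mathbb Q$-forms of one adelic group, and the twist $\tau$ measures their difference. For a well chosen torus the group is generated by subgroups of type $A$. On these, the two forms can be compared using abelian varieties. The passage to subgroups of type $A$ recalls Borovoi's work on canonical models, but we make no extension of the base field.

## Organization and conventions

Section 1 collects the inputs, and §2 treats period domains. Uniformization is proved in §§3–4. We study special points in §5 and rational structures in §6, and conclude in §7.

We write $k=\overline{\mathbb F}_p$ and $L=W(k)[1/p]$, and we embed $\bar L$ in $\mathbb C$ compatibly with $\overline{\mathbb Q}$. Maps of $k$-varieties are taken up to perfection, which does not affect convergent $F$-isocrystals. A *local system* on a rigid space is a sheaf of sets that is étale locally a disjoint union of finite étale covers. Numbering in [KSZ] refers to the version of November 2026.

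# 1. Integral models and motives

In this section we state the results that we use and reformulate Theorem 1.

**1.1.** Let $q=p^r$ be the residue cardinality of $\mathfrak p$, and $\Phi$ the $q$-Frobenius. Let $\mu$ be the conjugacy class of $\mu_h^{-1}$ for $h\in X$.

Fix $b\in G(L)$ such that the affine Deligne–Lusztig variety $\mathfrak X=X_\mu(b)$ is non-empty. Put
$$J=J_b(\mathbb Q_p),\qquad \mathbb G=J\times G(\mathbb A_f^p),\qquad \Phi_b=(b\sigma)^r .$$
The irreducible components of $\mathfrak X$ are perfectly projective. The group $J$ acts with compact open stabilizers $J_{\bar x}$, and every quasi-compact subset of $\mathfrak X$ is fixed pointwise by an open subgroup.

The integral local Shimura variety $\mathcal M^{\rm int}$ classifies shtukas bounded by $\mu$, with an identification of the associated bundle on the Fargues–Fontaine curve with $\mathcal E_b$ [SW]. Its reduced locus is $\mathfrak X$. Its generic fibre $\mathcal M$ has a specialization map $\mathrm{sp}$ to $\mathfrak X$, whose fibres over $k$-points we call residue discs [Gl].

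The infinite level space $\mathcal M_\infty$ is a $G(\mathbb Q_p)$-torsor over the admissible locus $\mathcal U$ in the flag variety $\mathcal F$. The group $J$ acts freely on $\mathcal M_\infty$.

**1.2.** Fix a neat level $K^p$. The following hold for almost all $p$.

**(A)** ([BST], [MY].) There is a smooth model $\mathscr S=\varprojlim\mathscr S_{K'}$ with an action of $G(\mathbb A_f^p)$, and $\mathscr S\to\mathscr S_{K^p}$ is a $K^p$-torsor. The scheme $\mathscr S_{K^p}$ is the complement of a relative normal crossings divisor in a smooth projective model of a toroidal compactification.

**(B)** ([MY], with [Ito] and [IKY].) The $K_p$-torsor on the generic fibre extends to a $G(\mathbb A_f^p)$-equivariant shtuka on $\mathscr S$. Its bundle on the curve comes from a convergent $G$-isocrystal $\mathcal E$ on $\mathscr S_k$.

Let $k'\supset k$ be algebraically closed, $x\in\mathscr S(k')$, and $\tau:\mathcal E_x\cong\mathcal E_b$. The shtuka at $x$ is then a point $\bar x\in\mathfrak X(k')$. The horizontal extension of $\tau$ defines a map of formal completions
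$$\theta:\widehat{\mathscr S}_x^{\,\diamondsuit}\longrightarrow \mathcal M^{\rm int}_{/\bar x},$$
and this map is an isomorphism. Every point of $\mathfrak X(k)$ arises in this way. The $\mu$-ordinary locus is dense in $\mathscr S_k$.

**(C)** ([KP], [HKKP], and [Ki] for factors of abelian type.) Over a finite extension of $\mathbb F_q$, the adjoint $\ell$-adic local systems for $\ell\ne p$ and the adjoint isocrystal on $\mathscr S_{K^p}$ have the same Frobenius polynomials. Their geometric monodromy is dense in $G^{\rm ad}$, so they are pure of weight zero by [La].

**(D)** The Hodge conjecture for CM abelian varieties [OAI] implies the Tate and Hodge standard conjectures for abelian varieties over $k$ ([Mi99], [Mi02]). Reduction therefore gives a tensor functor $R$ from CM Hodge structures to abelian motives over $k$, compatible with $\ell$-adic and crystalline realizations. By [LR, §4] and [Mi94, §§3–4], the target with its realizations is the category of representations of the pseudo-motivic gerb, and $R$ corresponds to the canonical morphism to the Serre group.

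We use this in the following form. A special point datum $s=(T,i,h)$ gives a motive with $G$-structure $R_s$. Its realizations, a $G(\mathbb A_f^p)$-torsor and a $G$-isocrystal, are those at the reduction of the point $[i\circ h,1]$. They are $T$-equivariantly isomorphic to the realizations of the admissible morphism $\phi(s)$, by an isomorphism that identifies $\mathrm{Aut}^\otimes(R_s)$ with $I_{\phi(s)}$.

A sufficiently divisible power of Frobenius on $R_s$ is an element $\gamma_0\in T(\mathbb Q)$. Its image in $\mathbb G$ is $p^{n\nu_b}$ times an element of a compact subgroup, for some $n>0$. Its centralizer in $\mathbb G$ is $I_{\phi(s)}(\mathbb A_f)$.

**Lemma 1.3.** *Let $R$ be a discrete valuation ring of residue characteristic $p$. A $\mathrm{Frac}(R)$-point of $\mathscr S_{K^p}$ extends to $R$ if, for one $\ell\neq p$, inertia has finite image on the $\ell$-adic local system.*

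*Proof.* By Abhyankar's lemma the local system is tame along the boundary, with the same local monodromy as in characteristic zero. If the closed point lands in the boundary, inertia acts through powers of $\exp(\sum m_iN_i)$ with all $m_i>0$. The $N_i$ span a strictly convex cone, so this element has infinite order. ∎

**1.4.** Let $\mathcal A_b$ be the set of isomorphism classes of admissible morphisms $\phi$ equipped with a point of $X^p(\phi)$ and an identification of their isocrystal with $\mathcal E_b$. This is a $\mathbb G$-set. Its orbits correspond to the classes $\phi$ with isocrystal $b$, and its stabilizers are the discrete groups $I_\phi(\mathbb Q)$.

The part of the right side of Theorem 1 belonging to $b$ is $J\backslash(\mathcal A_b\times\mathfrak X(k))$, with Frobenius acting by $\Phi_b$.

Let $\mathcal L$ be the $\mathbb G$-set of pairs $(x,\tau)$ as in (B), with $x\in\mathscr S(k)$. The Newton stratum of $b$ in $\mathscr S(k)$ is $J\backslash\mathcal L$. Write $\mathcal L_{\bar x}$ for the fibre of $\mathcal L$ over $\bar x\in\mathfrak X(k)$. The group $J_{\bar x}\times K^p$ acts freely on it. We shall prove that $\mathcal L\cong\mathcal A_b\times\mathfrak X(k)$.

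# 2. Rational curves in period domains

In this section $G$ is any unramified group over $\mathbb Q_p$. We bound the non-admissible locus and deduce a criterion for a local system to be constant.

**2.1.** For an extension $C/C'$ of complete algebraically closed fields, let $d(C/C')$ be the transcendence degree of the residue extension plus the rational rank of the quotient of value groups. It is additive in towers and invariant under tilting.

Fix such a field $C_0\supset L$. For a subset $Z$ of a partially proper locally spatial diamond over $C_0$, let $\dim Z$ be the supremum of $d(C_z/C_0)$ over its rank one geometric points. For a variety this is the usual dimension. For $H^0$ of a bundle of positive slopes, or $H^1$ of a bundle of negative slopes, it is the absolute value of the degree.

For a subset of a quotient stack $[A/H]$, take the dimension of its preimage in $A$ and subtract $\dim H$. By additivity of $d$, this is independent of the presentation, and
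$$\dim f^{-1}(Z)\le \dim Z+e \tag{2.1.1}$$
whenever $f$ is representable with geometric fibres of dimension at most $e$.

**Lemma 2.2.** *Let $P\subset P'$ be parabolic subgroups, and fix a $P'$-bundle on the curve over $C_0$. Its reductions to $P$ for which the bundle $\mathcal T=\mathfrak p'/\mathfrak p$ has positive slopes and degree $e$ form a diamond of dimension at most $e$.*

*Proof.* These reductions are sections of a smooth projective scheme $Y$ over the curve, and they form a diamond by [FS, IV.4.2]. Let $s$ be one, defined over $C$. We find a subfield of definition $C_1$ with $d(C_1/C_0)\le e$.

Suppose a bundle has non-negative slopes, and a linear form on one of its fibres is non-zero on the positive part. Then the kernel of the form again has non-negative slopes. Indeed, a quotient of the kernel of negative degree would come from a slope zero quotient through which the form factors.

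Applying this $e$ times, we choose distinct points $\infty_1,\dots,\infty_e$ of the curve over $C_0$, and coordinate functions $t_i$ on the fibres $Y_{\infty_i}$ defined over $C_0$. The common kernel $\mathcal T'\subset\mathcal T$ of the forms $dt_i$ at $s(\infty_i)$ is then semistable of slope zero. Let $C_1$ be the complete algebraically closed field generated over $C_0$ by the values $t_i(s(\infty_i))$. Then $d(C_1/C_0)\le e$.

By v-descent it suffices to show that the two pullbacks $s_1,s_2$ of $s$ to $\mathrm{Spd}\,C\times_{\mathrm{Spd}\,C_1}\mathrm{Spd}\,C$ agree. This space is connected. Embed all its residue fields in one extension $C'$ of $C$, using the first projection.

Over a fundamental annulus of the curve, the open cell identifies sections near $s_1$ with small sections $v$ of $\mathcal T$. If $v$ represents $s_2$, the gluing condition and the equalities $t_i(s_1(\infty_i))=t_i(s_2(\infty_i))$ give
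$$\Lambda v=O(\|v\|^2),\qquad \Lambda=(\varphi-1,dt_1,\dots,dt_e).$$
Since $H^1(\mathcal T')=0$, the map $\Lambda$ is a surjection of $\mathbb Q_p$-Banach spaces. Its kernel $H^0(\mathcal T')$ is finite-dimensional.

By the open mapping theorem, every sufficiently small such $v$ has the same norm as an element of $\ker\Lambda$. These norms form a countable set. For small $\epsilon$, the function $\min(\|v\|,\epsilon)$, extended by $\epsilon$ where $v$ is undefined, is therefore continuous with countable image. It vanishes on the diagonal, so it vanishes identically. ∎

We consider $P$-bundles for standard parabolics $P=MU$, always assuming that the induced $G$-bundle has trivial Kottwitz invariant. For a Galois orbit $\alpha$ of simple roots outside $M$, let $m_\alpha$ be the degree of the sum $\omega_\alpha$ of the corresponding fundamental weights. This is an integer.

The slope vector $\vartheta$ is the projection of $\sum m_\alpha\bar\alpha^\vee$ to the centre of $M$, where the bar denotes Galois average. Write $\vartheta\le0$ if all $m_\alpha\le0$, and put $\delta=-\deg\mathfrak u$.

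**Proposition 2.3.** *If $\vartheta\le0$, the locus $Z\subset\mathrm{Bun}_P^\vartheta$ where the induced $G$-bundle is not semistable has dimension at most $\delta-2$.*

*Proof.* Let $\mathrm{Bun}_P^c$ be the stratum where the Levi bundle has class $c$, with slope vector $\nu_c$. Trivialize the unipotent torsor along a divisor $D$ such that $\mathfrak u(-D)$ has negative slopes. This presents the stratum as a quotient of an iterated fibration in the spaces $H^1$ of the graded pieces of $\mathfrak u(-D)$. Hence
$$\dim \mathrm{Bun}_P^c=\delta-\langle2\rho_M,\nu_c\rangle .$$
We prove $\dim Z\le\delta-n$ first for $n=1$ and then for $n=2$, each time by descending induction on $P$.

*Suppose $c$ is basic.* If $\vartheta=0$, the $G$-bundle is semistable. Otherwise $(\vartheta,\vartheta)>0$ forces $\langle\alpha,\vartheta\rangle<0$ for some simple $\alpha$ outside $M$. Adjoin its orbit to $M$ to get $P'\supset P$. The induced degree satisfies $\vartheta'\le0$, and $\mathfrak p'/\mathfrak p$ has positive slopes and degree $\delta-\delta'$. Lemma 2.2, (2.1.1) and induction give the bound.

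*Suppose $c$ is not basic.* The only case left is $n=2$ and $\langle2\rho_M,\nu_c\rangle=1$. Write $\nu_c=\vartheta+\sum e_\beta\bar\beta^\vee$ over the simple orbits of $M$. Then $e_\beta\ge0$ and $\sum e_\beta=\frac12$.

The Harder–Narasimhan reduction identifies the stratum with the basic stratum for a smaller parabolic $P_1$, with $\delta_1=\delta-1$. Its new degrees are the integers $\langle\omega_\beta,\vartheta\rangle+e_\beta$. We have $\langle\omega_\beta,\vartheta\rangle\le0$, because the projection of a simple coroot to the centre of $M$ is a non-negative combination of simple coroots. So these integers are at most $0$, and the case $n=1$ for $P_1$ applies. ∎

**Theorem 2.4.** *There is a Levi subgroup $M$, containing the centralizer of $\nu_b$, with the following properties. The open orbit in $\mathcal F$ of a parabolic with Levi $M$ is an affine bundle $r$ over a flag variety $\mathcal F_M$ of $M$. We have $\mathcal U=r^{-1}(\mathcal U_M)$, where $\mathcal U_M$ is the admissible locus for $M$. Finally,*
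$$\dim(\mathcal F_M\smallsetminus\mathcal U_M)\le\dim\mathcal F_M-2 .$$

*Proof.* Let $P$ be the Harder–Narasimhan parabolic of $\mathcal E_b$. The modification of $\mathcal E_b$ at a point of $\mathcal F$ inherits a reduction to $P$, whose degree $\vartheta_S$ depends only on the $P$-orbit $S$ of the point. The degree is smallest on the open orbit $S_0$. Since $\mu$ is minuscule, on an orbit of codimension one it increases by a single simple coroot.

As $\mathcal U$ is open and non-empty, $\vartheta_{S_0}\le0$. Obtain $M$ by adjoining to the Levi of $P$ the simple roots with $m_\alpha<0$, and let $P_M\supset P$ be the corresponding parabolic. The $P_M$-reduction has degree zero on the open $P_M$-orbit, and has a positive degree on every other orbit. This proves $\mathcal U=r^{-1}(\mathcal U_M)$.

Now replace $G$ by $M$, so that all $m_\alpha(\vartheta_{S_0})\le-1$. Then $\vartheta_S\le0$ for every orbit $S$ of codimension at most one.

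A fibre of $S\to\mathrm{Bun}_P^{\vartheta_S}$ is an $\mathrm{Aut}_P(\mathcal E_b)$-torsor over a subset of the space $S'$ of modifications of inverse type. Its dimension is at most $\dim S'+\deg\mathfrak u_b$. The two bundles $\mathfrak p$, before and after modification, contain their intersection with colengths $\dim S$ and $\dim S'$. Hence $\dim S'+\deg\mathfrak u_b=\dim S-\delta$. By Proposition 2.3 and (2.1.1), the non-admissible locus of $S$ has dimension at most $\dim S-2$. ∎

In the Hodge–Newton irreducible case $M=G$, which gives Theorem 3.

**Corollary 2.5.** *Let $\mathcal N$ be a local system on $\mathcal U_M$. Suppose that for every map $R\times\mathbb P^1\to\mathcal U_M$, with $R$ a smooth affinoid, sections along $R\times\{0\}$ extend to $R\times\mathbb P^1$. Then $\mathcal U_M$ is connected, and every germ of $\mathcal N$ extends to a global section after a finite extension of $L$.*

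*Proof.* We first note that a closed subset $Z'$ of a smooth irreducible variety $R$, with $\dim Z'<\dim R$, does not disconnect it. Join two given points outside $Z'$ by a family of smooth curves that sweeps out $R$. Over a point of the parameter space with maximal $d$, the curve meets $Z'$ only in points with $d=0$. These are endpoints of the Berkovich curve, and removing them leaves it connected.

Fix a classical point $y_0\in\mathcal U_M$. Let $y$ be a geometric point of $\mathcal U_M$ in general relative position to $y_0$. Consider maps $f:\mathbb P^1\to\mathcal F_M$ of a fixed large class such that $f^*T(-2)$ is globally generated. They form a smooth irreducible variety [KiP], on which evaluation at three distinct points is smooth.

The stabilizer of $(y_0,y)$ is connected. So the maps with $f(0)=y_0$ and $f(\infty)=y$ form a smooth irreducible variety $R_y$. By Theorem 2.4 and (2.1.1), those which leave $\mathcal U_M$ form a closed subset of dimension less than $\dim R_y$. Its complement is non-empty and connected.

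Let $R^0$ be the space of all these curves contained in $\mathcal U_M$, with $y$ varying. Evaluation at $\infty$ maps $R^0$ smoothly onto a dense Zariski open subset of $\mathcal U_M$, with geometrically connected fibres. A germ at $y_0$ extends over $R^0\times\mathbb P^1$ by hypothesis. Its value along $\infty$ descends to that open subset, and then extends across the Zariski closed complement. ∎

# 3. Horizontal sections

In this section we show that $\mathcal L$ behaves like a local system over $\mathfrak X$.

Let $V$ be a smooth connected $k$-variety. A *horizontal section* over $V$ is a map $f:V\to\mathscr S$ together with an isomorphism $\tau:f^*\mathcal E\cong\mathcal E_b$ of convergent $G$-isocrystals. It induces maps $V\to\mathfrak X$ and $V(k)\to\mathcal L$.

Let $C$ be the completed algebraic closure of $k((t))$. Every $v\in V(k)$ is the centre of an $\mathcal O_C$-point with generic image.

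**Lemma 3.1.** *Two horizontal sections which induce the same map $V\to\mathfrak X$, and agree at one $k$-point, are equal. A horizontal section is constant on each connected component of a fibre of $V\to\mathfrak X$.*

*Proof.* Take a generic $\mathcal O_C$-point centred at the given point. The two sections give it the same image under $\theta$, so by (B) the two maps $f$ agree. The two isomorphisms $\tau$ then differ by an element of $J$, which is trivial. For the second assertion, compare with a constant section on the normalization of any curve in the fibre. ∎

Call $g\in G(\mathbb A_f^p)$ *generic* if, for some $\ell$, all powers of $g_\ell$ are strongly regular semisimple.

**Lemma 3.2.** *Every $x\in\mathscr S(k)$ is fixed by a generic element.*

*Proof.* We may assume $K^p$ is a product. Write $\Phi^nx=x\gamma$ with $\gamma\in K^p$. Whenever $a^{-1}\gamma a\in K^p$, the point $xa$ maps to the finite set $\mathscr S_{K^p}(\mathbb F_{q^n})$. So these conjugates fall into finitely many $K^p$-conjugacy classes.

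After replacing $\gamma$ by a power, the semisimple part of $\gamma_\ell$ is a limit of such conjugates. Hence $\gamma_\ell$ is semisimple, as in [BST, §6]. Take a further power so that its centralizer $I_\ell$ is connected and unchanged by passing to powers. By (C), we can choose $\ell$ so that $I_\ell$ is split.

The same finiteness shows that the elements of $I_\ell(\mathbb Q_\ell)$ fixing $x$ modulo $K^{p,\ell}$ form a cocompact lattice. It is Zariski dense by the Borel density theorem. Roots of unity of bounded degree over $\mathbb Q_\ell$ have bounded order, so the lattice contains an element all of whose powers are strongly regular. ∎

**Lemma 3.3.**

1. *Let $V\to\mathscr S_{K^p,k}$ be a map from a smooth projective variety, with finite $\ell$-adic monodromy for one $\ell\ne p$. After a finite étale cover of $V$, the map lifts to $\mathscr S$ and $\mathcal E$ becomes constant.*
2. *Let $\eta$ be a geometric point of $\mathscr S_k$ fixed by a generic element. Then the closure $Y$ of its image at any finite level is proper and has finite $\ell$-adic monodromy for some $\ell\ne p$.*

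*Proof.* (1) We may assume the $\ell$-adic monodromy is trivial, and descend to a finite field. By (C), the adjoint local systems and the adjoint isocrystal have the Frobenius polynomials of constant objects. By Chebotarev, their semisimplifications are geometrically constant. By purity, they are geometrically semisimple ([De, 3.4.1], [Ke]).

The objects attached to $G^{\rm ab}$ come from a zero-dimensional Shimura variety. So all geometric monodromy groups lie in the finite centre of $G_{\rm der}$. Since $\pi_1(V)$ is topologically finitely generated, one finite étale cover kills them all.

(2) Descend $Y$ to a finite field. The Galois group of its function field acts by $\eta\mapsto\eta\rho(w)$. The fixed locus of the generic element $g$ is defined over $\mathbb F_q$, so $\rho(w)g\rho(w)^{-1}$ fixes $\eta$. The stabilizer of $\eta$ is discrete, so an open subgroup of the Galois group centralizes $g$.

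Thus the connected $\ell$-adic monodromy group lies in a torus. By [De, 1.3.8] the geometric monodromy is finite. Lemma 1.3 then shows that $Y$ is proper. ∎

**Proposition 3.4.** *Let $V$ be smooth, projective and connected, with a map to $\mathfrak X$. Let $v\in V(k)$ have image $\bar x$. Every $l\in\mathcal L_{\bar x}$ extends to a horizontal section over a pointed finite étale cover of $(V,v)$, inducing the given map to $\mathfrak X$.*

*Proof.* Write $l=(x,\tau)$. Choose a generic $\mathcal O_C$-point $c$ of $V$ centred at $v$. By (B), its image in $\mathfrak X$ corresponds to a point $\tilde c\in\mathscr S(\mathcal O_C)$ centred at $x$.

By Lemma 3.2, $l$ is fixed by some $(j,g)\in\mathbb G$ with $g$ generic. After taking a power, $j$ fixes the image of $V$ pointwise. Then $g$ fixes $\tilde c$.

Apply Lemma 3.3 to a suitable alteration $V_1$ of the closure of $(c,\tilde c)$ in $V\times\mathscr S_{K^p}$. We obtain a horizontal section $s$ over $V_1$ passing through $l$. It induces the given map to $\mathfrak X$, since it does so at the generic point $c$.

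By Lemma 3.1, $s$ is constant on connected components of the fibres of $V_1\to V$. So its map to $\mathscr S$ and its values in $\mathcal L$ factor through the Stein factorization. They therefore define maps on a normal finite Galois cover $V_2\to V$, with group $H$.

If $h\in H$ fixes a point of $V_2$, then $s$ and $h^*s$ agree there. They are equal by Lemma 3.1, applied on an alteration. So the stabilizer $H_1$ of $s$ contains every inertia group, and $V_2/H_1$ is étale over $V$. The map to $\mathscr S$ descends to $V_2/H_1$. By Lemma 3.3(1), $\tau$ descends after a further finite étale cover. ∎

The horizontal sections over étale covers of $V$ thus form a disjoint union $\mathcal L_V$ of finite étale covers, with fibres the sets $\mathcal L_{\bar x}$. It carries an action of $J_V\times G(\mathbb A_f^p)$, where $J_V$ is the pointwise stabilizer of the image of $V$.

**Lemma 3.5.** *Let $g$ be generic and $\bar x\in\mathfrak X(k)$. Consider the pairs $(j,l)$ with $l\in\mathcal L_{\bar x}$ fixed by $(j,g)$. They form finitely many orbits under $J_{\bar x}\times Z_{K^p}(g)$.*

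*Proof.* Let $\Sigma\subset\mathscr S(k)$ be the set of underlying points, and put $K'=K^p\cap gK^pg^{-1}\cap g^{-1}K^pg$. If two points of $\Sigma$ differ by $\kappa\in K'$, the commutator of $\kappa$ and $g$ lies in $K^p$ and fixes a point. So it is trivial. It therefore suffices to show that $\Sigma$ has finite image in $\mathscr S_{K'}$.

Let $Y$ be an irreducible component of the closure of this image. On the preimage of $Y$ we have $xg=x\kappa(x)$, where $\kappa$ is a morphism to the profinite set $K^p$. So $\kappa=1$ on any irreducible component meeting $\Sigma$.

By Lemma 3.3, there is a horizontal section over some smooth projective $V$ that surjects onto $Y$. The points of $V$ above the image of $\Sigma$ map into $J\bar x$. This orbit meets the image of $V$ in a finite set. By Lemma 3.1 those points have finite image in $Y$, so $Y$ is a point. ∎

# 4. Uniformization

We now pass to the generic fibre and prove that $\mathcal L$ is a product.

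**4.1.** Write $\mathrm{Sh}$ for the Shimura variety at infinite level. For a smooth rigid space $W\to\mathcal U$, let $\mathcal N(W)$ be the set of $G(\mathbb Q_p)$-equivariant maps
$$W\times_{\mathcal U}\mathcal M_\infty\longrightarrow\mathrm{Sh}.$$
This is a $\mathbb G$-equivariant sheaf. Given a lift $y:W\to\mathcal M$, a section is a map $W\to\mathrm{Sh}_{K_p}$ together with an isomorphism of $K_p$-torsors. On a connected $W$, two sections with the same germ at one point are equal.

**Lemma 4.2.** *At a classical point $w\in W$, the stalk of $\mathcal N$ is $\mathcal L_{\mathrm{sp}\,y(w)}$. Every germ is pulled back from a unique section over the residue disc in $\mathcal M$.*

*Proof.* The value of a germ at $w$ is a point $z$ defined over one finite extension of $L$ at all prime-to-$p$ levels. By Lemma 1.3 it reduces to some $x\in\mathscr S(k)$. The isomorphism of crystalline representations gives $\tau$ with $(x,\tau)\in\mathcal L_{\mathrm{sp}\,y(w)}$ and $\theta(z)=y(w)$.

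By (B), $\theta^{-1}$ is a section over the residue disc with the same value. Two germs with the same value agree. Indeed, a de Rham $K_p$-torsor determines its filtered bundle with connection [LZ], so the two germs have the same period map. The period map is étale on the residue disc of $x$. ∎

**Lemma 4.3.** *Let $B$ be an irreducible component of $\mathfrak X$. There are a smooth projective $V$ surjecting onto $B$, a formally smooth formal scheme $\mathfrak V$ with reduction $V$, and a smooth map $\mathfrak V_\eta\to\mathcal M$ with the following properties.*

1. *Its image contains every point whose rank one generization specializes into $B$.*
2. *On any smooth $W\to\mathfrak V_\eta$, the sheaf $\mathcal N$ is the pullback of $\mathcal L_V$.*

*In particular $\mathcal N$ is a local system on $\mathcal U$.*

*Proof.* By (B) and Proposition 3.4, we can choose $V\subset\mathbb P^n$ carrying a horizontal section $(f,\tau)$. Let $\mathfrak V$ be the completion of $\mathbb P^n\times\mathscr S_{K^p}$ along the graph of $f$.

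Modulo some pseudo-uniformizer, a perfectoid point of $\mathfrak V$ factors through $V$. So $\tau$ trivializes its bundle on the curve, and we get $y:\mathfrak V_\eta\to\mathcal M$. Consider the points with a given specialization $v\in V(k')$. By (B), on these $y$ is the projection from the product of a residue disc of $\mathbb P^n$ and a residue disc of $\mathcal M$. Hence $y$ is smooth and reaches every rank one point specializing into $B$. Both spaces are partially proper, which gives (1).

Let $(f',\tau')$ be a horizontal section over a finite étale cover $V'$, and lift $V'$ to $\mathfrak V'\to\mathfrak V$. Let $T$ be the tube of the graph of $f'$ in $\mathfrak V'\times\mathscr S_{K^p}$. It maps to all prime-to-$p$ levels, because $f'$ does. As before, $\tau'$ gives $y':T\to\mathcal M$.

By (B), the locus $y'=y$ in $T$ is étale over $\mathfrak V'_\eta$ and bijective on rank one geometric points. It is also partially proper over $\mathfrak V'_\eta$, so it maps isomorphically. This gives a section of $\mathcal N$ over $\mathfrak V'_\eta$.

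We have defined a map from the pullback of $\mathcal L_V$ to $\mathcal N$, bijective on classical stalks by Lemma 4.2. Each classical germ of the source extends to a finite étale cover. Since sections on a connected space are determined by one germ, the map is an isomorphism. ∎

**Lemma 4.4.** *Let $\mathcal U_0\subset\mathcal U$ be quasi-compact, open and connected. Every classical germ of $\mathcal N|_{\mathcal U_0}$ lies in a sub-local system $\Sigma$ carrying an action of a profinite group $\Delta$. The action is free, with finitely many orbits on stalks.*

*Proof.* Choose an étale cover $W\to\mathcal U_0$ by finitely many affinoids, each lifting to a space $\mathfrak V_\eta$. Then $J_0\times G(\mathbb A_f^p)$ acts on $\mathcal N|_W$ for a compact open $J_0\subset J$.

After shrinking $J_0$, this action descends to $\mathcal U_0$. It suffices to compare the two actions at one classical point of each of the finitely many components of $W\times_{\mathcal U_0}W$. Such a point gives two lifts to $\mathcal M$ of a small polydisc $D\subset\mathcal U$, each inside a residue disc. Elements of $J$ close to $1$ preserve both lifts. Both actions are then the action on $\mathcal N(D)$ given by the $J$-equivariance of $\mathcal N$.

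By Lemma 3.2, the given germ is fixed by some $(j,g)$ with $g$ generic. Taking a power, we may assume $j\in J_0$. Let $\Sigma$ be the fixed subsheaf of $(j,g)$, and $\Delta$ the centralizer of $(j,g)$ in $J_0\times K^p$. Now apply Lemma 3.5. ∎

**Theorem 4.5.** *The sheaf $\mathcal N$ is constant on $\mathcal U$.*

*Proof.* We check the hypothesis of Corollary 2.5. Let $R$ be connected. The image of $R\times\mathbb P^1$ lies in some $\mathcal U_0$, and a section along $R\times\{0\}$ lies in some $\Sigma$ as in Lemma 4.4.

For each open normal $\Delta'\subset\Delta$, the quotient $\Sigma/\Delta'$ is a finite étale cover. Since $\mathbb P^1$ is simply connected, the section extends uniquely in each quotient. On stalks we have $\Sigma=\varprojlim\Sigma/\Delta'$. So these compatible sections determine a monodromy-invariant element of every stalk, that is, a section of $\Sigma$. Thus all germs on $\mathcal U_M$ extend to global sections.

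Next we extend from $\mathcal U_M$ to $\mathcal U$. Étale locally on $\mathcal U_M$, write the affine bundle $r$ as $W\times A$, with $W$ affinoid. For a small ball $A_\epsilon\subset A$, the map $W\times A_\epsilon\to\mathcal U$ lifts to some $\mathfrak V_\eta$, and the lift has the same reduction as its zero section. By Lemma 4.3, $\mathcal N$ on $W\times A_\epsilon$ is pulled back from $W$.

An element of $Z_M(\mathbb Q_p)\subset J$ acts trivially on $W$ and expands $A_\epsilon$ to exhaust $A$. So $\mathcal N$ is pulled back from $\mathcal U_M$. Finally, the sections are defined over $L$, because they are so on a residue disc. ∎

**4.6.** Put $\mathrm{Ig}=\mathcal N(\mathcal U)$. By Lemma 4.2 there is a $\mathbb G$-equivariant bijection
$$\mathcal L\cong\mathrm{Ig}\times\mathfrak X(k).$$
Write $[\iota,\bar x]$ for the point of $\mathscr S(k)$ underlying $(\iota,\bar x)$.

Evaluation gives a map $u:\mathrm{Ig}\times\mathcal M_\infty(\bar L)\to\mathrm{Sh}(\bar L)$. It identifies the quotient by $J$ with the set of points that reduce into the Newton stratum of $b$. The stabilizer $\Gamma_\iota\subset\mathbb G$ of $\iota$ is discrete, since it meets $J_{\bar x}\times K^p$ trivially.

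# 5. Special points

In this section we determine the action of Frobenius and the groups $\Gamma_\iota$.

Let $T_p\subset J_b$ be a maximal torus. Its fixed points in $\mathcal F$ correspond to its cocharacters $\mu_T$ in the class $\mu$. Call $\mu_T$ *admissible* if its Galois average is $\nu_b$. This is exactly the condition that the fixed point lie in $\mathcal U$ [RZ, 1.21].

Admissible cocharacters exist. Indeed, $T_p$ transfers to the quasi-split group $G$, and by Steinberg's theorem we may assume $b\in T_p(L)$. Then [KSZ, Lemma 3.3.6] applies.

**Lemma 5.1.** *Let $(j,g)\in\Gamma_\iota$ with $j\in T_p$. Let $y\in\mathcal M_\infty(\bar L)$ lie over the point given by an admissible $\mu_T$, and write $u(\iota,y)=[h,a]\in\mathrm{Sh}(\mathbb C)$.*

1. *There is $\gamma\in G(\mathbb Q)$ fixing $h$, conjugate to $g$ in $G(\mathbb A_f^p)$, and geometrically conjugate to $j$.*
2. *If $g$ is generic, then $h$ factors through the torus $T=G_\gamma$, and $\mu_h=\mu_T^{-1}$. The group $T(\mathbb Q)$ embeds in $\Gamma_\iota$, by algebraic maps at each place.*

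*Proof.* We have $jy=yj'$ for some $j'\in G(\mathbb Q_p)$ geometrically conjugate to $j$. Then $u(\iota,y)$ is fixed by $(j',g)$. By cuspidality, $\mathrm{Sh}(\mathbb C)=G(\mathbb Q)\backslash X\times G(\mathbb A_f)$, which gives (1).

In (2), $\gamma$ is strongly regular and commutes with $h$. So $h$ factors through $T$, and all of $T(\mathbb Q)$ fixes the point. By §4.6 this gives the embedding, with $T$ acting on the isocrystal by functoriality. Both $\mu_T$ and $\mu_h^{-1}$ split the Hodge filtration, so they are equal. ∎

**Lemma 5.2.** *Every $\Gamma_\iota$ contains an element $(j,g)$ with $g$ generic and $j$ semisimple.*

*Proof.* By Lemma 3.2 there is $(j,g)\in\Gamma_\iota$ with $g$ generic and $j\in J_{\bar x}$. Choose $a\in J$ such that $a^mja^{-m}$ tends to the semisimple part $j_s$. After taking a power of $(j,g)$, all these conjugates lie in $J_{\bar x}$.

The point $(a^m\iota,\bar x)$ is fixed by $(a^mja^{-m},g)$. By Lemma 3.5, the elements $a^mja^{-m}$ lie in finitely many conjugacy classes of the compact group $J_{\bar x}$. Hence $j_s$ is conjugate to $j$. ∎

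Thus every isogeny class contains the reduction of a special point.

**Proposition 5.3.** *We have $\Phi[\iota,\bar x]=[\iota,\Phi_b\bar x]$.*

*Proof.* Suppose first that $b$ is $\mu$-ordinary. Then $\mathcal U_M$ is a single point, fixed by $J$ and by the Weil group of $E_{\mathfrak p}$, and $J$ is transitive on $\mathfrak X(k)$. Choose $y$ above this point, and a Frobenius element $w$ of the Weil group. Then $wy=yg_0$ for some $g_0\in G(\mathbb Q_p)$, which does not change when $y$ is replaced by a $J$-translate.

By Lemmas 5.1 and 5.2, $z=u(\iota,y)$ is special, for a torus $T$ with $\mu_T$ defined over $E_{\mathfrak p}$. The action of $w$ on $z$ is given by the global reciprocity law for $T$, and its action on $y$ by the local one. These agree, so $wz=zg_0$, and $w$ fixes $\iota$.

Hence every ordinary $x$ has a lift $z$ such that $zg_0$ reduces to $\Phi x$. The induced isogeny of shtukas is the Frobenius isogeny.

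Now fix any prime-to-$p$ level $K'$. Let $Z$ be the normalization of $\mathscr S_{K'}\times\mathscr S_{K'}$ in the Hecke correspondence attached to $g_0$. By Lemma 1.3, $Z$ is proper over $\mathscr S_{K'}$. On a normal flat scheme, homomorphisms of shtukas extend from the generic fibre [PR, Theorem 2.7.7]. So the Hecke isogeny extends over $Z$.

Consider the locus in $Z_k$ of points lying over a pair $(x,\Phi x)$ at which this isogeny is Frobenius. It is closed. Its image in $\mathscr S_{K',k}$ is closed and contains the ordinary locus, so it is everything.

Given $x=[\iota,\bar x]$ for arbitrary $b$, lift a point of this locus to characteristic zero. We obtain $z=u(\iota,y)$ with $\mathrm{sp}(y)=\bar x$ and $\mathrm{sp}(yg_0)=\Phi_b\bar x$, such that $zg_0$ reduces to $\Phi x$ at level $K'$. Since $zg_0=u(\iota,yg_0)$, the formula holds at level $K'$, and hence at all levels. ∎

**Proposition 5.4.** *Let $T(\mathbb Q)\subset\Gamma_\iota$ be as in Lemma 5.1, with Frobenius element $\gamma_0$. The centralizer of $\gamma_0$ in $\mathbb G$ has a $\mathbb Q$-form $I_\iota$, anisotropic over $\mathbb R$ modulo $Z_G$, such that $\Gamma_\iota=I_\iota(\mathbb Q)$.*

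*Proof.* Write $\Gamma=\Gamma_\iota$. Let $I_v$ be the local centralizers of $\gamma_0$, and $\mathbb I\subset\mathbb G$ their restricted product. Each $I_v$ is a form of $G_{\gamma_0}$.

*Step 1: $\Gamma$ is a cocompact lattice in $\mathbb I$.* The element $\gamma_0$ is bounded modulo the centre of $\mathbb G$. So the commutator of any element of $\Gamma$ with $\gamma_0^{n!}$ tends to $1$. By discreteness, $\Gamma\subset\mathbb I$.

Choose $m,n$ such that $\Phi_b^m\bar x=\gamma_{0,p}^n\bar x$ and the prime-to-$p$ part of $\gamma_0^n$ lies in $K^p$. By Proposition 5.3, for every $a\in\mathbb I$ the point $[a\iota,\bar x]$ maps into the finite set $\mathscr S_{K^p}(\mathbb F_{q^m})$. This gives cocompactness.

Elements of a cocompact lattice have closed conjugacy classes, so they are semisimple. By Lemma 5.1(1), the trace of an element of $\Gamma$ in a representation of $G$ is a rational number, the same at every place.

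*Step 2: the $\mathbb Q$-form.* We use Vinberg's argument with traces. Fix a faithful representation of $G$. Let $A$ be the quotient of $\mathbb Q[\Gamma]$ by the radical of the trace form, and $I$ the Zariski closure of $\Gamma$ in $A^\times$.

For each $v$, the algebra $A\otimes\mathbb Q_v$ is the quotient of the $\mathbb Q_v$-span of $\Gamma$ in the $v$-adic realization by its radical. So $I_{\mathbb Q_v}$ is a quotient of the Zariski closure of $\Gamma$ in $I_v$.

At a prime $\ell$ where $I_\ell$ is split, this closure is $I_\ell$ by Borel density. The span is then semisimple, and $I_{\mathbb Q_\ell}=I_\ell$. Comparing dimensions, the closure is $I_v$ for every $v$, and $I_{\mathbb Q_v}=I_v$. The discriminant of the trace form is a unit at almost all $v$, so $I(\mathbb A_f)=\mathbb I$.

*Step 3: $\Gamma=I(\mathbb Q)$.* By Lemma 5.1(1), elements of $\Gamma$ have adjoint eigenvalues of absolute value one. Since $\Gamma$ is Zariski dense in the reductive group $I$, it is bounded in $(I/Z_G)(\mathbb R)$, and this group is compact. By cuspidality $I(\mathbb Q)$ is discrete in $\mathbb I$. So it contains $\Gamma$ with finite index.

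Any maximal torus $T'\subset I$ therefore contains a generic element of $\Gamma$. Lemma 5.1(2), applied to that element, gives $T'(\mathbb Q)\subset\Gamma$. Every element of $I(\mathbb Q)$ lies in a maximal torus. ∎

**5.5.** Let $T$ be a cuspidal $\mathbb Q$-torus, with embeddings of $T_{\mathbb A_f^p}$ in $G_{\mathbb A_f^p}$ and of $T_{\mathbb Q_p}$ in $J_b$ as maximal tori. Let $\mu_T$ be admissible, and define $h$ by $\mu_h=\mu_T^{-1}$.

Let $\mathcal P$ be the set of $G(\mathbb Q)$-conjugacy classes of embeddings $i:T\to G$ satisfying two conditions. First, $(T,i,h)$ is a special point datum. Second, its realizations are $T$-equivariantly isomorphic to the given ones.

**Proposition 5.6.** *The fixed sets $\mathrm{Ig}^{T(\mathbb Q)}$ and $\mathcal A_b^{T(\mathbb Q)}$ are free $T(\mathbb A_f)/T(\mathbb Q)$-sets. In both cases, the special point construction identifies the set of orbits with $\mathcal P$.*

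*Proof.* Freeness holds because a fixed point has stabilizer $I(\mathbb Q)$ with $T\subset I$, and $I(\mathbb Q)\cap T(\mathbb A_f)=T(\mathbb Q)$.

Fix $y$ over the point given by $\mu_T$. For $\iota$ fixed by $T(\mathbb Q)$, Lemma 5.1 gives $u(\iota,y)=[i\circ h,a]$ with $i\in\mathcal P$. Two elements give the same class if and only if their images differ by an element of $G(\mathbb A_f)$ that centralizes $T$. This means that they lie in one $T(\mathbb A_f)$-orbit, since $u(\cdot,y)$ is injective.

Conversely, let $i\in\mathcal P$. The special point $[i\circ h,1]$ has good reduction by Lemma 1.3, so it equals some $u(\iota',y')$. An isomorphism of realizations moves $\iota'$ into $\mathrm{Ig}^{T(\mathbb Q)}$, and moves $y'$ into $yG(\mathbb Q_p)$.

For admissible morphisms, [KSZ, Theorem 3.3.9] says that every $\phi$ with $T\subset I_\phi$ and $\mu_T$ admissible is conjugate, compatibly with $T$, to some $\phi(T,i,h)$. Suppose $g\in G(\overline{\mathbb Q})$ conjugates $i$ to $i'$ and $\phi(T,i,h)$ to $\phi(T,i',h)$. Both morphisms factor through the same morphism to $T$. If it sends a lift of $w\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ to $t_w\rtimes w$, then
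$$g\,i(t_w)\,w(g)^{-1}=i'(t_w)=g\,i(t_w)\,g^{-1}.$$
So $g\in G(\mathbb Q)$. ∎

# 6. Rational structures

A special point datum $s=(T,i,h)$ gives two $\mathbb Q$-forms of the centralizer of $\gamma_0$: the group $I_\iota$ of its reduction, and $I_{\phi(s)}=\mathrm{Aut}^\otimes(R_s)$. In this section we prove that they agree for enough $s$.

**Definition 6.1.** A maximal torus $T$ in a reductive $\mathbb Q$-group $I$ is *good* if $\mathrm{Lie}\,I$ is generated by $\mathrm{Lie}\,T$ and the Lie algebras of the $\mathbb Q$-simple subgroups of type $A$ normalized by $T$.

This depends only on the Galois action on the roots.

**Lemma 6.2.** *If $I^{\rm ad}(\mathbb R)$ is compact, then $I$ has a good maximal torus.*

*Proof.* We may take $I$ absolutely simple over a totally real field, and not of type $A$. Let $S$ be the finite set of places where $I$ is not quasi-split. It contains the real places.

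Every Galois action on the root system that lifts the diagram action $\rho$ is realized by a maximal torus of the quasi-split form ([Gi], [Ra]). If this torus is anisotropic at all places of $S$, it transfers to $I$ locally everywhere, and hence globally [LR, Lemma 5.6]. We choose the action as follows.

*If $-1$ lies in the Weyl group,* use $\chi\rho$ for a quadratic character $\chi$. Choose $\chi$ non-trivial on the local kernel of $\rho$ at each place of $S$. This is possible because $\rho$ is trivial at real places, while a non-archimedean local field has at least three quadratic extensions. The orbit of each simple root spans a subsystem of type $A_1^m$.

*In type $D_n$ with $n$ odd,* let Galois act on the basis vectors $e_i$ by quadratic characters $\chi_i$, whose product is the character defining $\rho$. Choose all $\chi_i$ non-trivial at the places of $S$. The subsystems $\{\pm e_i\pm e_j\}$ are stable and of type $A_1^2$.

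*In type $E_6$,* let $\epsilon$ be the quadratic character defining $\rho$, and $w$ a Weyl element of order three with no fixed vector. Use $\epsilon\,w^\psi$, where $\psi$ is a cubic character that is non-trivial at the finite places of $S$. Every root $\alpha$ lies in the stable subsystem $\pm\{\alpha,w\alpha,w^2\alpha\}$, of type $A_2$. ∎

**Proposition 6.3.** *If $T$ is good in $I_{\phi(s)}$, then $I_\iota=I_{\phi(s)}$ as $\mathbb Q$-forms.*

*Proof.* Regard $T$ as a subgroup of $G$, and put $z=[h,1]$. The groups $I_\iota$, $I_{\phi(s)}$ and $G_{\gamma_0}$ contain $T$ and have the same roots.

Let $\Psi$ be a Galois-stable closed subsystem that defines a $\mathbb Q$-simple subgroup of type $A$. Denote the three corresponding subgroups by $I_{\iota,\Psi}$, $I_{\phi,\Psi}$ and $H\subset G$. It suffices to show that the first two induce the same $\mathbb Q$-structure on the realizations of $\mathfrak h=\mathrm{Lie}\,H$. For this we find a Zariski dense set of elements of $I_{\phi,\Psi}(\mathbb Q)$ which act on these realizations as elements of $I_{\iota,\Psi}(\mathbb Q)$ do.

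If $h$ centralizes $H$, the elements of $H(\mathbb Q)$ fix $z$ and act on $R_s$. They give such a set.

Otherwise $TH$ carries a Shimura datum of type $A$. The simply connected cover $\tilde H$ is a special unitary group for a central simple algebra $B$ over a CM field. So there is a unitary PEL datum $(H',h')$ with derived group $\tilde H$ and the same adjoint datum. The point $z'=[h',1]$ is special. Let $A_0$ be the reduction of the corresponding CM abelian variety.

The Hodge structure $\mathfrak h$ is the same for $h$ and $h'$. By (D),
$$\mathrm{Lie}\,I_{\phi,\Psi}=\mathrm{Hom}(\mathbf 1,R(\mathfrak h)).$$
Since $R$ is a tensor functor, this is the Lie algebra of the special unitary group $\tilde I$ of $\mathrm{End}_B(A_0)_{\mathbb Q}$, compatibly with realizations.

Choose a small level at $p$ for $H'$. Let $D$ be a small $p$-adic polydisc around $z'$, contained in the deformation space of $A_0$. It lifts to infinite prime-to-$p$ level.

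Let $g\in\tilde I(\mathbb Q)$ be $p$-adically close to $1$. By Serre–Tate theory it acts on the deformation space, and it preserves $D$. It moves $z'$ to its translate by the prime-to-$p$ Hecke operator $g^p\in\tilde H(\mathbb A_f^p)$. Parallel transport along $D$ between these two points is the crystalline realization of $g$.

The connected component containing $D$ is the connected Shimura variety of $\tilde H$. It maps $\tilde H(\mathbb A_f^p)$-equivariantly to the Shimura variety of $TH$, and then to $\mathrm{Sh}_{K_p}$, sending $z'$ to $z$. If $D$ is small, its image lies in the residue disc of $z$. So $g^p$ fixes the reduction of $z$, and there is an element $(j,g^p)\in\Gamma_\iota=I_\iota(\mathbb Q)$. It lies in $I_{\iota,\Psi}$, because its $\ell$-adic components do.

The element $j$ is also computed by parallel transport along $D$. The $p$-adic local system $\mathfrak h$ on $D$ is the same whether it is defined by $H'$ or by $TH$. So $j$ acts on the isocrystal of $\mathfrak h$ as $g$ does. By weak approximation, these $g$ are Zariski dense. ∎

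# 7. Proof of the main results

**Proposition 7.1.** *The $\mathbb G$-sets $\mathrm{Ig}$ and $\mathcal A_b$ are isomorphic.*

*Proof.* Let $\Lambda=I(\mathbb Q)$ be a stabilizer occurring in either set, and let $N$ be its normalizer in $\mathbb G$. In each set, the points with stabilizer exactly $\Lambda$ form a free $N/\Lambda$-set. We must show that the two numbers of $N$-orbits are equal.

We claim that $\Lambda\cdot Z_I(\mathbb A_f)$ has finite index in $N$. Up to torsion, $\gamma_0$ is the only element of $Z_I(\mathbb Q)$ that equals $p^{n\nu_b}$ times a bounded element of $\mathbb G$. This follows from the cuspidality of $Z_I^0$. So $N$ centralizes a power of $\gamma_0$, and $N\subset I(\mathbb A_f)$.

Elements of $N$ map to $I^{\rm ad}(\mathbb Q)$. Hence $N/\Lambda Z_I(\mathbb A_f)$ embeds in the kernel of
$$H^1(\mathbb Q,Z_I)\longrightarrow\prod_{v<\infty}H^1(\mathbb Q_v,Z_I),$$
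which is finite. This proves the claim.

It therefore suffices to give a $Z_I(\mathbb A_f)$-equivariant bijection between the two sets of points with stabilizer $\Lambda$. By Lemma 6.2, choose a good torus $T\subset I$, and choose an admissible $\mu_T$.

For each element of $\mathcal P$, fix the isomorphism of realizations given by (D). Proposition 5.6 then gives a $T(\mathbb A_f)$-equivariant bijection
$$\mathrm{Ig}^{T(\mathbb Q)}\cong\mathcal A_b^{T(\mathbb Q)}.$$
All elements of $\mathcal P$ have the same $\gamma_0$ and the same roots, so $T$ is good for each of them. By Proposition 6.3, the bijection preserves stabilizers. Restrict it to the points with stabilizer $\Lambda$. ∎

*Proof of Theorem 1.* By §4.6 and Proposition 7.1, the Newton stratum of $b$ is
$$J\backslash(\mathrm{Ig}\times\mathfrak X(k))\cong J\backslash(\mathcal A_b\times\mathfrak X(k)),$$
equivariantly for $G(\mathbb A_f^p)$. By Proposition 5.3, Frobenius acts through $\Phi_b$. Now take the union over $b$ and use §1.4. ∎

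*Proof of Theorem 2.* Push forward an automorphic local system from any prime-to-$p$ level to $\mathscr S_{K^p}$. The result is tame along the relative normal crossings boundary in (A). So its compactly supported cohomology is the same on the two geometric fibres. Thus $\mathscr S$ has well-behaved $\mathbf H^*_c$ in the sense of [KSZ].

Theorem 1 is therefore Conjecture 1 of [KSZ] with $\tau$ trivial. Theorem 4 of [KSZ] deduces the point counting formula from that conjecture, and Theorem 3 of [KSZ] stabilizes it. Both hold for arbitrary Shimura data. ∎
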